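\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathrm U}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\sH}{\mathscr H}
\newcommand{\sI}{\mathscr I}
\newcommand{\sP}{\mathscr P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\pr}{\mathsf p}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
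\DeclareMathOperator{\adj}{adj}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Archimedean newforms and Rankin--Selberg integrals]{Local newforms for archimedean unitary and orthogonal groups and Rankin--Selberg integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish a theory of local newforms for unitary and orthogonal groups over $\R$ and $\C$. In every signature, an irreducible representation has at most one line of newforms, and all oldforms arise from it through invariant differential operators. For $\U(n+1,n)$, $\SO(n+1,n)$ and $\SO_{2n+1}(\C)$ we prove that every generic representation has a newform, that its level is given by the conductor of the $L$-parameter, and that the oldforms obey the $p$-adic dimension formulas. We also prove that the Rankin--Selberg integral of the newform against any spherical representation of $\GL_n$ is exactly the expected quotient of $L$-factors.
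\end{abstract}
\maketitle

\section{Introduction}

A theory of newforms does three things for a representation of a group over a local field. It distinguishes a line, it recovers the conductor from the position of this line in a filtration by levels, and it produces the $L$-factor from a single zeta integral. Over $p$-adic fields such a theory was built for $\GL_2$ by Casselman \cite{Cas} and for $\GL_n$ by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}; the oldforms were described by Reeder \cite{Ree}. Roberts and Schmidt \cite{RS} treated $\mathrm{PGSp}_4$, and Miyauchi \cite{Miy} the unramified $\U_{2,1}$. For $\SO_{2n+1}$ there is a conjecture of Gross \cite{Gro}, studied by Tsai \cite{Tsa} and Cheng \cite{Che25,Che26}. For even unitary groups see Atobe \cite{Ato}.

\subsection{Results of Atobe--Oi--Yasuda, Cheng and Humphries}
In the unramified $p$-adic group $\U_{2n+1}$, Atobe, Oi and Yasuda \cite{AOY} introduced open compact subgroups $K_{n,m}$, each meeting $\U_{2n}$ in a hyperspecial subgroup. They proved that a tempered representation $\pi$ has fixed vectors only if it is generic, and that these first appear, on a line, when $m$ is the conductor $a_\pi$. Cheng \cite{Che22} showed that every generic $\pi$ satisfies
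\begin{equation}\label{E:padic}
\dim\pi^{K_{n,m}}=\binom{\lfloor (m-a_\pi)/2\rfloor+n}{n}\qquad(m\ge a_\pi).
\end{equation}
Assuming an identity of $\gamma$-factors (see also \cite{CW}), he further showed that the Rankin--Selberg integral of a newform against an unramified representation $\tau$ of a general linear group is a constant multiple of $L(s,\pi\times\tau)/L(2s,\tau,\mathrm{As})$.

A global integral has archimedean factors as well, and a global newform needs a component at infinity. For $\GL_2$ this was supplied by Popa \cite{Pop}, and for $\GL_n$ by Humphries \cite{Hum}, who replaced congruence subgroups by spherical harmonics. For the other classical groups, the exact evaluations that we know of concern spherical representations or small rank. Ishii and Stade computed the integrals for spherical principal series of the split real group $\SO_{2n+1}\times\GL_n$ \cite{IS13}, and recently for $\SO_{2n}\times\GL_n$ and $\mathrm{Sp}_{2n}\times\GL_n$ \cite{IS26}. Koseki and Oda \cite{KO} and Ishikawa \cite{Ish} treated the discrete series of $\U(2,1)$.

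\subsection{Main results of this paper}
We construct the archimedean theory in all ranks. Let $G$ be a unitary or orthogonal group over $\R$ or $\C$, let $v_0$ be a vector of norm one in its defining space, and let $H$ be the stabilizer of $v_0$. Choose a maximal compact subgroup $K$ of $G$ such that $R=K\cap H$ is maximal compact in $H$. The group $R$ plays the role of the hyperspecial subgroup of $\U_{2n}$.

The quotient $K/R$ is a sphere. Let $\cH_m$ be its space of spherical harmonics of degree $m$. For a representation $\pi$ of $G$, let $\pi(m)$ be the space of $R$-fixed vectors whose $K$-types occur in $\cH_m$. The space of all $K$-finite $R$-fixed vectors and its filtration by \emph{level} are
\[
\pi^R=\bigoplus_{m\ge0}\pi(m),\qquad \pi_m=\bigoplus_{m'\le m}\pi(m').
\]
If $\pi^R\ne0$, let $m_\pi$ be the least $m$ with $\pi(m)\neq0$. Following \cite{Hum}, a non-zero vector $v_\pi\in\pi(m_\pi)$ is a \emph{newform}, and the vectors of higher level are \emph{oldforms}.

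The algebra $\cD$ of invariant differential operators on $H/R$ acts on $\pi^R$. Let $r$ be the real rank of $H$. Harish-Chandra's isomorphism identifies $\cD$ with the symmetric polynomials in $\la_1^2,\dots,\la_r^2$, with $\la_1\cdots\la_r$ adjoined if $H$ is $\SO(r,r)$ or $\SO_{2r}(\C)$. Let $\cD_j$ consist of the elements of degree at most $j$ in the variable $\la_1$.

\subsubsection{Multiplicity one}
The first theorem needs neither a quasi-split group nor a generic representation.

\begin{thm}\label{T:1}
Let $G$ be $\U(p+1,q)$, $\OO(p+1,q)$ or $\OO(p+1,\C)$ with $p\ge1$, so that $H$ is $\U(p,q)$, $\OO(p,q)$ or $\OO(p,\C)$. Let $\pi$ be an irreducible representation of $G$ with $\pi^R\neq0$.
\begin{itemize}
\item[(1)] The space $\pi(m_\pi)$ is one-dimensional.
\item[(2)] For $j\ge0$ we have $\pi_{m_\pi+j}=\cD_j\,v_\pi$. In particular, $\dim\pi_{m_\pi+j}\le\binom{\lfloor j/2\rfloor+r}{r}$.
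\item[(3)] If $\pi$ is tempered, then $\pi^R$ is free of rank one over $\cD$, so equality holds in $(2)$.
\end{itemize}
\end{thm}

\subsubsection{Conductor and dimension formula}
Now let $n\ge1$ and let $G$ be one of the following groups. Here $d$ is the dimension of the Euclidean space in which $K/R$ is the unit sphere.
\[
\begin{array}{c|c|c|c|c|c|c}
\text{type}&G&H&E&\ell&\ve&d\\ \hline
\mathrm U&\U(n+1,n)&\U(n,n)&\C&1&1&2n+2\\
\mathrm R&\SO(n+1,n)&\SO(n,n)&\R&2&0&n+1\\
\mathrm C&\SO_{2n+1}(\C)&\SO_{2n}(\C)&\C&1&0&2n+1
\end{array}
\]
The $L$-parameter of an irreducible representation $\pi$ gives a representation $\phi_\pi$ of the Weil group of $E$ of dimension $2n+\ve$. Write
\[
L(s,\phi_\pi)=\prod_{j=1}^{2n+\ve}\Gamma_E(s+\nu_j),\qquad a_\pi=\frac1\ell\sum_j\nu_j .
\]
Then $2a_\pi$ is the conductor exponent, in the sense of \cite{Hum}, of the transfer of $\pi$ to $\GL_{2n+\ve}(E)$.

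\begin{thm}\label{T:2}
Let $\pi$ be an irreducible representation of a group of type $\mathrm U$, $\mathrm R$ or $\mathrm C$.
\begin{itemize}
\item[(1)] If $\pi$ is generic, then $\pi_m=0$ for $m<a_\pi$, the space $\pi(a_\pi)$ is a line $\C v_\pi$, and $f\mapsto fv_\pi$ is an isomorphism from $\cD_j$ onto $\pi_{a_\pi+j}$ for all $j\ge0$. Thus
\[
\dim\pi_{a_\pi+j}=\binom{\lfloor j/2\rfloor+n}{n}+(1-\ve)\binom{\lfloor (j-1)/2\rfloor+n}{n}.
\]
\item[(2)] If $\pi$ is not generic, then $\pi^R$ is a torsion $\cD$-module. If in addition $\pi$ is tempered, then $\pi^R=0$.
\end{itemize}
\end{thm}

Some comments are in order.
\begin{itemize}
\item[(1)] In type U the formula is \eqref{E:padic}. In types R and C it is the one predicted for $p$-adic $\SO_{2n+1}$ in \cite{Tsa}.
\item[(2)] In types R and C, an element of $K$ sending $v_0$ to $-v_0$ acts on $\pi(m)$ by $(-1)^m$. It therefore acts on $v_\pi$ by the root number $(-1)^{a_\pi}$ of $\phi_\pi$, like an Atkin--Lehner involution.
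\item[(3)] For a generic discrete series with infinitesimal character $(\mu_j)$, the level is $\sum|\mu_j|$ in type U and $\sum(|\mu_j|+\frac12)$ in type R. In general $v_\pi$ does not lie in the minimal $K$-type, so it differs from the vector proposed at the real place in \cite{Gro}.
\end{itemize}

\subsubsection{Rankin--Selberg integrals}
Let $\pi$ be generic, and let $W_v$ be the Whittaker function of $v\in\pi$. Let $\tau$ be the spherical principal series of $\GL_n(E)$ with parameter $\mu\in\C^n$, and $W_\mu$ its normalized spherical Whittaker function. The conventions are fixed in \S\ref{SS:setup}. For $v\in\pi^R$ and the spherical section, the Rankin--Selberg integral for $G\times\GL_n(E)$ of \cite{GPSR,Tam,Sou} becomes, by the Iwasawa decomposition,
\begin{equation}\label{E:RS}
\Psi(v,\la)=\int_{Z_n\backslash\GL_n(E)}W_v(\hat a)\,W_\mu(a)\,|\det a|_E^{s-(n+\ve)/2}\,da,\qquad \la_i=\mu_i+s-\tfrac12 .
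\end{equation}
It converges for $\Re s\gg0$. Let $\varrho$ be the Asai representation in type U and $\wedge^2$ in types R and C.

\begin{thm}\label{T:3}
Let $\pi$ be an irreducible generic representation of a group of type $\mathrm U$, $\mathrm R$ or $\mathrm C$. There is a unique newform $v_\pi$ such that, for all spherical $\tau$ and $\Re s\gg0$,
\[
\Psi(v_\pi,\la)=\frac{L(s,\phi_\pi\otimes\phi_\tau)}{L(2s,\tau,\varrho)} .
\]
The integrals of the oldforms are $\Psi(fv_\pi,\la)=f(\la)\Psi(v_\pi,\la)$ for $f\in\cD$.
\end{thm}

We comment on this result too.
\begin{itemize}
\item[(1)] The theorem covers all generic representations, the discrete series included. For spherical $\pi$ in type R it is the formula of \cite{IS13}, which we do not use.
\item[(2)] Theorem \ref{T:1} is proved by Gelfand's trick and classical invariant theory. It turns $\pi^R$ into a ring of polynomials in $\la$, as happens in \cite{Ree,Che22} with the Hecke algebra in place of $\cD$. On this ring the Laplacian of the sphere acts as a difference operator, whose shape is forced by the fact that it preserves levels. The resulting difference equation determines $\Psi(v_\pi,\la)$, and no explicit Whittaker function is needed. For $n=1$ the operator is a case of that of the Wilson polynomials. Operators of a similar shape occur in the Gelfand--Tsetlin realizations of \cite{GKL}.
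\item[(3)] We do not treat the integrals for $\GL_k$ with $k<n$, and we do not compute $m_\pi$ for the remaining signatures in Theorem \ref{T:1}.
\end{itemize}

\subsection{Organization of the paper}
The level raising operators and a symbol calculus are set up in \S\ref{S:harm}, and Theorem \ref{T:1} is proved in \S\ref{S:pf1}. In \S\ref{S:RS} we study the Rankin--Selberg integrals and deduce that $\pi^R$ is free for generic $\pi$. The difference operator is computed in \S\ref{S:diff}. Theorems \ref{T:2} and \ref{T:3} are proved in \S\ref{S:pf23}.

\subsection{Notation and conventions}
The field $E$ is $\R$ for real orthogonal groups and $\C$ otherwise, $|\cdot|_E$ is its normalized absolute value, and $\ell=2/[E:\R]$. Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. Then
\[
|x|_E^\ell=|x|^2,\qquad \Gamma_E(s+\ell)=\frac{s}{2\pi}\,\Gamma_E(s).
\]
Representations are Casselman--Wallach representations, functionals are continuous, and induction is normalized.

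A minimal parabolic subgroup of $H$ fixes the flag spanned by isotropic vectors $e_1,\dots,e_r$. If $z_1,\dots,z_r$ are its characters on the successive quotients, put $\chi_\la=\prod|z_j|_E^{\la_j}$. Let $I(\la)$ be the representation of $H$ induced from $\chi_\la$, and $\xi_\la$ its spherical vector with $\xi_\la(1)=1$. We identify $D\in\cD$ with the polynomial $f$ for which $D\xi_{-\la}=f(\la)\xi_{-\la}$. The standard basis of $\C^n$ is $\ee_1,\dots,\ee_n$. For spherical analysis we refer to \cite{Hel}.

\section{Spherical harmonics and level raising operators}\label{S:harm}

In this section and the next, $G$ is as in Theorem \ref{T:1}.

\subsection{The groups}
We realize $G$ in $\GL_{p+q+1}(E)$ by means of the form $\mathrm{diag}(1_{p+1},-1_q)$, with $q=0$ for $\OO(p+1,\C)$, and take $v_0$ to be the first basis vector. Let $(\cdot,\cdot)$ be the standard positive Hermitian product. Then $K$ consists of the unitary matrices in $G$, and the Cartan complement $\fp$ consists of the Hermitian matrices in $\fg$. The orbit $S=Kv_0=K/R$ is the unit sphere of a real vector space $V_1$, which is $\C^{p+1}$ for the unitary group and $\R^{p+1}$ otherwise. We view $\cH_m$ as the space of harmonic polynomials of degree $m$ on $V_1$. The $\cH_m$ have no $K$-types in common.

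We identify $S(\fp_\C)$ with the polynomials on $\fp$ by the trace form, and write $\sym:S(\fp_\C)\to U(\fg_\C)$ for the symmetrization map.

\subsection{Level raising operators}
For $X\in\fp$ let $X_H\in\fp\cap\fh$ be obtained by deleting the first row and column. The eigenvalues of $X_H$ are $\pm x_1,\dots,\pm x_r$ and zeros. Since $\det(u-X_H)=(\adj(u-X)v_0,v_0)$ and $K$ is transitive on $S$, we can write
\begin{equation}\label{E:theta}
(\adj(u-X)\xi,\xi)=\sum_{j=0}^r(-1)^j\theta_j(X,\xi)\,u^{p+q-2j}\qquad(\xi\in V_1).
\end{equation}
Each $\theta_j$ is $K$-invariant, of degree $2j$ in $X$ and quadratic in $\xi$. We have $\theta_0=|\xi|^2$, and $\theta_j(X,v_0)$ is the $j$-th elementary symmetric function of $x_1^2,\dots,x_r^2$. Put
\[
D_j=\sym\theta_j(\cdot,v_0)\in U(\fh_\C)^R\qquad(1\le j\le r).
\]

\begin{lm}\label{L:raise}
\begin{itemize}
\item[(1)] For every representation $\pi$ we have $D_j\pi_m\subset\pi_{m+2}$.
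\item[(2)] The $D_j$ are algebraically independent in $\cD$, and $\cD_{2l}=\cD_{2l+1}$ is spanned by the products of at most $l$ of them.
\end{itemize}
\end{lm}

\begin{proof}
(1) The $K$-translates of $D_j$ span a quotient of $S^2V_1\otimes\C$. So for $v\in\pi(m)$, the $K$-types generated by $D_jv$ occur in $S^2V_1\otimes\cH_m$. In standard coordinates, the weights of this representation have $\ell^1$-norm at most $m+2$. Every constituent of $\cH_{m'}$ has a weight of norm $m'$, and (1) follows.

(2) The top homogeneous part of the polynomial $D_j$ is a non-zero multiple of the $j$-th elementary symmetric function of the $\la_i^2$. By the fundamental theorem on symmetric polynomials, it suffices to show that $D_j$ has degree at most $2$ in $\la_1$. Its value at $-\la$ is obtained by applying the constant coefficient operator dual to $\theta_j(\cdot,v_0)$ to $\xi_\la(\exp X)$ at $X=0$, where $X\in\fp\cap\fh$. The function $\xi_\la(h)$ is a product of powers of the norms $\|h^{-1}(e_1\wedge\dots\wedge e_i)\|$. Only the exponent for $i=1$ involves $\la_1$, and it is an affine function of $\la$.

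We may take $e_1$ to be a unit vector in the span of two basis vectors. Give the entry $X_{ab}$ the weight $0$, $1$ or $2$, according to how many of $a,b$ index one of these two vectors. As $\theta_j(\cdot,v_0)$ is a sum of principal minors, its monomials have weight at most $4$. On the other hand, all monomials of
\[
\Theta(X)=\|\exp(-X)e_1\|^2-1=\sum_{k\ge1}\frac{(-2)^k}{k!}(X^ke_1,e_1)
\]
have weight at least $2$. So in the expansion $(1+\Theta)^c=\sum_k\binom ck\Theta^k$ only the terms with $k\le2$ contribute, and these have degree at most $2$ in $c$.
\end{proof}

\subsection{Symbols}
Let $\sH$ be the convolution algebra of $K$-finite distributions on $G$ supported in $K$ \cite[Chapter I]{KV}. The $K$-finite vectors of an irreducible representation $\pi$ form a simple $\sH$-module. The projection onto $\pi(m)$ is given by an idempotent $\pr_m\in\sH$, the zonal harmonic of degree $m$, which is a function of $\Re(kv_0,v_0)$ on $K$. Put $\sH_{m',m}=\pr_{m'}\sH\pr_m$.

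As a vector space, $\sH$ is the tensor product of $\sym S(\fp_\C)$ and the space of $K$-finite functions on $K$. We filter it by the degree in $S(\fp_\C)$, which we call the \emph{order}. Attach to $\sym(f)*\varphi$ the kernel
\begin{equation}\label{E:kernel}
(X;k,k')\longmapsto f(k^{-1}Xk)\,\varphi(k^{-1}k').
\end{equation}
Since $[\fp,\fp]\subset\mathfrak k$, this identifies $\gr\sH$ with the $K$-finite kernels on $\fp\times K\times K$ that are polynomial in $X$ and invariant under the diagonal action of $K$. The product is the composition of integral operators on $L^2(K)$ for fixed $X$.

In this picture $\pr_m$ is the projection onto $\cH_m\subset L^2(S)$, and $D_j$ acts on $L^2(S)$ as multiplication by $\theta_j(X,\cdot)$. Thus $\gr\sH_{m',m}$ consists of the $K$-invariant polynomials $P(X;w,z)$ on $\fp\times V_1\times V_1$ that lie in $\cH_{m'}$ as functions of $w$ and in $\cH_m$ as functions of $z$. A homogeneous polynomial of degree $m$ on $V_1$ is congruent modulo $|\xi|^2$ to a unique element of $\cH_m$, namely its orthogonal projection. Therefore $\gr\sH_{m',m}$ is the part of bidegree $(m',m)$ in $(w,z)$ of the ring
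\[
\sP=\bigl(\C[\fp\times V_1\times V_1]/(|w|^2,|z|^2)\bigr)^K .
\]
We call the image in $\sP$ of an element of $\sH_{m',m}$ its \emph{symbol}.

Transposition of matrices is an anti-involution of $G$ that preserves $K$, $R$ and $\fp$. It induces an anti-involution $T\mapsto{}^tT$ of $\sH$ that preserves the order and fixes every $\pr_m$.

\begin{lm}\label{L:symbol}
Let $T\in\sH_{m',m}$ have symbol $P$.
\begin{itemize}
\item[(1)] The symbol of $\pr_{m'+2l}D_{j_1}\cdots D_{j_l}T$ is $\theta_{j_1}(X,w)\cdots\theta_{j_l}(X,w)P$.
\item[(2)] The symbol of $TD_j\pr_{m+2}$ is $\theta_j(X,z)P$.
\item[(3)] The symbol of ${}^tT$ is $P^t(X;w,z)=P(\bar X;\bar z,\bar w)$.
\end{itemize}
\end{lm}

\begin{proof}
Composition with a multiplication operator multiplies the kernel by the same function, in $w$ or in $z$. The projection onto the harmonics of top degree does not change the class in $\sP$. This gives (1) and (2). Part (3) follows from \eqref{E:kernel}, since ${}^tX=\bar X$ on $\fp$ and ${}^tk=\bar k^{-1}$ on $K$.
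\end{proof}

\begin{lm}\label{L:FFT}
The ring $\sP$ is generated by the $\theta_j(X,w)$ and $\theta_j(X,z)$ for $1\le j\le r$, together with elements of bidegree $(0,0)$ or $(1,1)$ that are homogeneous in $X$ and fixed by $P\mapsto P^t$.
\end{lm}

\begin{proof}
By the first fundamental theorem for orthogonal and unitary groups (see \cite{Pro}), the $K$-invariants on $\fp\times V_1\times V_1$ are generated by the $\tr X^k$ and the $(X^k\xi,\xi')$ with $\xi,\xi'\in\{w,z\}$ and $k\ge0$. They map onto $\sP$ by averaging over $K$. Since $X$ is Hermitian, $\tr X^k$, $(X^kz,w)$ and $(X^kw,z)$ are fixed by $P\mapsto P^t$. Finally
\[
\sum_{k\ge0}(X^k\xi,\xi)u^{-k-1}=\frac{(\adj(u-X)\xi,\xi)}{\det(u-X)} .
\]
By \eqref{E:theta}, each $(X^k\xi,\xi)$ is therefore a combination of the $\theta_j(X,\xi)$ whose coefficients are polynomials in the traces. The term with $j=0$ vanishes in $\sP$.
\end{proof}

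\section{Proof of Theorem \ref{T:1}}\label{S:pf1}

Put $m_0=m_\pi$. The element $-1$ is central in $G$ and acts on $\cH_m$ by $(-1)^m$, so only the levels $m=m_0+2l$ occur in $\pi$. For such $m$, let $\sI_m\subset\sH_{m,m_0}$ be the span of $\sH_{m,m_0-2}\sH_{m_0-2,m_0}$, with $\sI_m=0$ if $m_0<2$. It annihilates $\pi(m_0)$. By Lemma \ref{L:symbol}(2), every homogeneous multiple of $\theta_j(X,z)$ of bidegree $(m,m_0)$ is the symbol of an element of $\sI_m$. Hence, by Lemma \ref{L:FFT}, the space $\gr(\sH_{m,m_0}/\sI_m)$ is spanned by the products
\begin{equation}\label{E:mono}
\theta_{j_1}(X,w)\cdots\theta_{j_l}(X,w)\,P_0,
\end{equation}
where $P_0=P_0^t$ has bidegree $(m_0,m_0)$.

\smallskip
(1) Take $l=0$. Then $\sI_{m_0}$ is a two-sided ideal, stable under transposition, and transposition acts trivially on $\gr(\sH_{m_0,m_0}/\sI_{m_0})$. An involution that is trivial on the associated graded space is itself trivial. So the identity is an anti-automorphism of $\sH_{m_0,m_0}/\sI_{m_0}$, and this algebra is commutative. Its module $\pi(m_0)$ is simple and finite-dimensional, hence a line.

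\smallskip
(2) By Lemma \ref{L:symbol}(1), the product \eqref{E:mono} is the symbol of $\pr_mD_{j_1}\cdots D_{j_l}T_0$ for some $T_0\in\sH_{m_0,m_0}$. By (1), $T_0$ acts on $v_\pi$ by a scalar. Induction on the order now shows that if $T\in\sH_{m_0+2l,m_0}$ has order at most $i$, then
\begin{equation}\label{E:span}
Tv_\pi\in\operatorname{span}\bigl\{\pr_{m_0+2l}D_{j_1}\cdots D_{j_l}v_\pi:\ 2(j_1+\dots+j_l)\le i\bigr\}.
\end{equation}
Since $\pi$ is irreducible, the vectors $Tv_\pi$ exhaust $\pi(m_0+2l)$. By Lemma \ref{L:raise}(1), the vector $D_{j_1}\cdots D_{j_l}v_\pi$ differs from its projection to $\pi(m_0+2l)$ by an element of $\pi_{m_0+2l-2}$. Induction on $l$ and Lemma \ref{L:raise}(2) give $\pi_{m_0+2l}=\cD_{2l}v_\pi$. Finally, $\dim\cD_{2l}=\binom{l+r}{r}$.

\smallskip
(3) Let $\pi$ be tempered, and let $\varphi$ be the restriction to $H$ of the diagonal matrix coefficient of $v_\pi$. It is non-zero and bi-$R$-invariant. Let $a$ be an element of the split torus of $H$ acting on $e_j$ by $a_j$, with $a_1\ge\dots\ge a_r\ge1$. The modulus characters of the minimal parabolic subgroups satisfy $\delta_G(a)=\delta_H(a)\prod|a_j|_E$. Temperedness gives
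\[
|\varphi(a)|^2\delta_H(a)\ll(1+\log a_1)^k\prod_j|a_j|_E^{-1}
\]
for some $k$. So $\varphi\in L^2(H/R)$ by the Cartan decomposition. If $fv_\pi=0$ with $f\in\cD$, then $f$ vanishes almost everywhere on the support of the spherical transform of $\varphi$. The spherical Plancherel measure is absolutely continuous on $i\R^r$, so $f=0$. \qed

\section{Rankin--Selberg integrals}\label{S:RS}

From now on $G$ is of type U, R or C. In each type $\ell(d-1)=2n+\ve$.

\subsection{Setups}\label{SS:setup}
Let $J_k$ be the antidiagonal $k\times k$ matrix with entries $1$. We let $G$ preserve the form $\langle\cdot,\cdot\rangle$ with Gram matrix $J_{2n+1}$ in a basis $e_1,\dots,e_n,v_0,f_n,\dots,f_1$. The form is Hermitian in type U and symmetric otherwise. Again $K$ consists of the unitary matrices in $G$, and a unitary change of basis leads back to the model of \S\ref{S:harm}.

Let $B_G=T_GN_G$ and $B_H=T_HN_H$ be the upper triangular Borel subgroups, with modulus characters $\delta_G$ and $\delta_H$. For $a\in\GL_n(E)$, let $\hat a\in H$ act by $a$ on the span of the $e_j$ and preserve the span of the $f_j$. On $T_H$ we have $\delta_G(\hat a)=\delta_H(\hat a)|\det a|_E$. Let $B_n\supset Z_n$ be the upper triangular Borel and unipotent subgroups of $\GL_n(E)$. For $u\in V_H=v_0^\perp$ define $Y(u)\in\fg$ by
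\[
Y(u)x=\langle x,v_0\rangle u-\langle x,u\rangle v_0 .
\]
The map $Y$ is $\R$-linear and $H$-equivariant.

Put $\psi(x)=\exp(2\pi i\operatorname{Tr}_{E/\R}x)$. Whittaker functionals on $G$ are taken with respect to the character
\[
u\longmapsto\psi\bigl(u_{12}+\dots+u_{n-1,n}+c\,u_{n,n+1}\bigr),\qquad c=2^{(\ve-1)/2},
\]
of $N_G$. Its restriction to $\hat Z_n$ is also denoted by $\psi$. Let $\varphi_\la$ be the spherical vector of $\Ind_{B_n}^{\GL_n(E)}\chi_\la$ with $\varphi_\la(1)=1$, and put
\[
W_\la(a)=\prod_{i<j}\Gamma_E(1+\la_i-\la_j)\int_{Z_n}\varphi_\la(J_nza)\psi(z)\,dz .
\]
This function extends to an entire symmetric function of $\la$, of moderate growth in $a$ locally uniformly in $\la$ \cite{Jac,Wal}. With $\la$ as in \eqref{E:RS} we have $W_\la=W_\mu|\det|_E^{s-1/2}$, so $\Psi(v,\la)$ does depend only on $\la$.

We use the standard estimate for Whittaker functions \cite[\S15.2]{Wal}. Given $\pi$ and a Whittaker functional, there is $\vartheta\ge0$ such that for all $\vartheta'>\vartheta$ and $A>0$,
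\begin{equation}\label{E:gauge}
|W_v(\hat ak)|\le\|v\|\,\delta_G^{1/2}(\hat a)\prod_{j=1}^ny_j^{-\vartheta'}(1+y_j)^{-A}\qquad(a\text{ diagonal},\ k\in K)
\end{equation}
for some continuous seminorm $\|\cdot\|$. Here $y_j=|a_j/a_{j+1}|_E$ and $a_{n+1}=1$. If $\pi$ is tempered one can take $\vartheta=0$.

\subsection{Equivariant functionals}
A functional $\beta$ on $\pi$ has \emph{type $\la$} if
\[
\beta(\pi(b)v)=(\chi_\la^{-1}\delta_H^{1/2})(b)\,\beta(v)\qquad(b\in B_H).
\]
Then $v\mapsto\beta(\pi(\cdot)v)$ is an $H$-map to $I(-\la)$, so that
\begin{equation}\label{E:eigen}
\beta(fv)=f(\la)\beta(v)\qquad(f\in\cD,\ v\in\pi^R).
\end{equation}
Call $\la$ \emph{regular} if $1,\la_1,\dots,\la_n$ are linearly independent over $\mathbb Q$. Regular points are dense. For regular $\la$ the representation $I(-\la)$ is irreducible \cite{SV}. A non-zero $\beta$ of regular type thus maps the $K$-finite vectors of $\pi$ onto the $R$-finite vectors of $I(-\la)$. In particular it does not vanish on $\pi^R$.

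The Rankin--Selberg integral provides such functionals. With a right Haar measure on $B_n$, put
\[
\beta_\la(v)=\int_{B_n}W_v(\widehat{J_nb})\,(\chi_\la\delta_H^{-1/2})(\hat b)\,d_rb,\qquad
\mathcal C=\{\la:\Re\la_1>\dots>\Re\la_n>\vartheta-\tfrac12\}.
\]

\begin{lm}\label{L:conv}
For $\la\in\mathcal C$ the integral converges absolutely and defines a functional of type $\la$. It is holomorphic in $\la$, and bounded when $\Re\la$ stays in a compact subset of $\mathcal C$. For $v\in\pi^R$ and suitable measures,
\begin{equation}\label{E:unfold}
\Psi(v,\la)=\prod_{i<j}\Gamma_E(1+\la_i-\la_j)\,\beta_\la(v).
\end{equation}
\end{lm}

\begin{proof}
Insert the definition of $W_\la$ in \eqref{E:RS}, combine the integrals over $Z_n$ and $Z_n\backslash\GL_n(E)$, replace $a$ by $J_na$, and apply the Iwasawa decomposition. This gives \eqref{E:unfold} formally.

Now reverse these steps, with $\la$ replaced by $\Re\la$, with $\psi$ replaced by $1$, and with $|W_v|$ replaced by the majorant \eqref{E:gauge}. The integral over $Z_n$ is a convergent intertwining integral. What remains is a constant times
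\[
\int\prod_{j=1}^n|a_j|_E^{\Re\la_{n+1-j}+1/2}\,y_j^{-\vartheta'}(1+y_j)^{-A}\,d^\times a,
\]
which is finite for $\vartheta'$ close to $\vartheta$ and $A$ large. Equivariance under $\hat B_n$ is clear. The unipotent radical of the Siegel parabolic subgroup of $H$ is normalized by $\widehat{\GL}_n(E)$, and the Whittaker character is trivial on it, so $\beta_\la$ is invariant under it.
\end{proof}

\begin{lm}\label{L:nonzero}
If $\pi$ is generic and $\Re\la_1\gg\dots\gg\Re\la_n\gg0$, then $\beta_\la\neq0$.
\end{lm}

\begin{proof}
Let $\bar B_k$ be the lower triangular subgroup of $\GL_k(E)$, placed in the upper left corner of $\GL_n(E)$. For a suitable character $\chi$ of $\bar B_n$, we have $\beta_\la\circ\pi(\hat J_n)=\beta^{(n)}$, where
\[
\beta^{(k)}(v)=\int_{\bar B_k}W_v(\hat b)\chi(b)\,d_lb\qquad(0\le k\le n).
\]
The estimate in the last proof, applied to $\GL_k$, shows that all the $\beta^{(k)}$ are continuous functionals. Since $\beta^{(0)}(v)=W_v(1)$, it suffices to show that $\beta^{(k)}=0$ implies $\beta^{(k-1)}=0$.

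Write $b\in\bar B_k$ as $b'y$, where $b'\in\bar B_{k-1}$ and $y$ differs from the identity only in its $k$-th row. For $x\in E^k$ let $u(x)$ be $\hat z$ with $z=1+\sum x_jE_{j,k+1}$ if $k<n$, and $\exp Y(c^{-1}\sum x_je_j)$ if $k=n$. Then $W_v(\hat b\,u(x))=\psi((yx)_k)W_v(\hat b)$, so
\[
\beta^{(k)}(\pi(u(x))v)=\int\psi((yx)_k)\,\chi(y)\,\beta^{(k-1)}(\pi(\hat y)v)\,d_ly .
\]
This is a Fourier transform in the $k$-th row of $y$. If it vanishes for all $x$, the continuous function $y\mapsto\beta^{(k-1)}(\pi(\hat y)v)$ vanishes. Now take $y=1$.
\end{proof}

In what follows $\sum_\zeta$ runs over $\zeta=1$ if $E=\R$ and over $\zeta=1,i$ if $E=\C$. Put $\Delta_1=\sum_\zeta Y(\zeta e_1)^2$.

\begin{lm}\label{L:shift}
For $\la\in\mathcal C$ we have $\beta_\la(\Delta_1v)=-2^{1+\ve}\ell^{-2}\cdot4\pi^2\,\beta_{\la+\ell\ee_1}(v)$.
\end{lm}

\begin{proof}
Conjugation by $\widehat{J_nb}$ takes $Y(\zeta e_1)$ to $Y(\zeta b_{11}e_n)$. So $Y(\zeta e_1)$ multiplies $W_v(\widehat{J_nb})$ by $2\pi ic\operatorname{Tr}_{E/\R}(\zeta b_{11})$. The sum of the squares of these numbers is $-(4\pi c/\ell)^2|b_{11}|_E^\ell$.
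\end{proof}

\subsection{Oldforms of generic representations}\label{SS:old}
In types R and C, the full orthogonal group is $\tilde G=G\times\{\pm1\}$. Let $\pi^\pm$ be the two extensions of $\pi$ to $\tilde G$. The space $\pi(m)$ for $G$ is the space $\pi^+(m)$ for $\tilde G$ if $m$ is even, and $\pi^-(m)$ if $m$ is odd. So Theorem \ref{T:1} applies separately to the levels of each parity, with the subring $\cD^{\mathrm{ev}}$ of symmetric polynomials in the $\la_i^2$. In type U we put $\cD^{\mathrm{ev}}=\cD$.

In types R and C we have $\cD=\cD^{\mathrm{ev}}\oplus D_0\cD^{\mathrm{ev}}$ with $D_0=\la_1\cdots\la_n$. There is a $K$-invariant polynomial of degree $n$ in $X\in\fp$ and linear in $\xi\in V_1$. In type R it is the determinant of $\xi$ together with the $(n+1)\times n$ block of $X$, and in type C it is $\xi\wedge X^{\wedge n}$. Its value at $\xi=v_0$ changes sign under the elements of determinant $-1$ in the maximal compact subgroup of $\OO(V_H)$. So its symmetrization is a non-zero multiple of $D_0$, and $D_0$ reverses the parity of levels. The proof of Lemma \ref{L:raise}(1) gives $D_0\pi_m\subset\pi_{m+1}$.

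\begin{prop}\label{P:free}
Let $\pi$ be irreducible and generic. Then $\pi^R\ne0$, the space $\pi(m_\pi)$ is a line $\C v_\pi$, and $f\mapsto fv_\pi$ is an isomorphism from $\cD_j$ onto $\pi_{m_\pi+j}$. If $fv_\pi\in\pi(m_\pi+j)$, then $f$ has the parity of $j$ as a function of $\la_1$. Every non-zero functional of regular type is non-zero on $v_\pi$.
\end{prop}

\begin{proof}
By Lemma \ref{L:nonzero}, there is a non-zero functional of type $\la$ for all regular $\la$ in some open set. Let $\beta$ be any non-zero functional of regular type. It does not vanish on $\pi^R$.

In type U, Theorem \ref{T:1} gives $\pi_{m_\pi+j}=\cD_jv_\pi$. In types R and C, applying $D_0$ and \eqref{E:eigen} shows that $\beta$ is non-zero on the levels of each parity. By Theorem \ref{T:1} and \eqref{E:eigen}, it is non-zero on the newform of each parity. Let $v_\pi$ be the one of lower level. Then $D_0v_\pi$ is non-zero, of the opposite parity and of level at most $m_\pi+1$. So it is the other newform, and again $\pi_{m_\pi+j}=\cD_jv_\pi$, with the stated parities.

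In all types $\beta(v_\pi)\ne0$. If $fv_\pi=0$, then \eqref{E:eigen} shows that $f$ vanishes on a Zariski dense set, so $f=0$.
\end{proof}

\section{The Laplacian as a difference operator}\label{S:diff}

In this section $\pi$ is irreducible and generic, and we identify $\pi^R$ with $\cD$ by Proposition \ref{P:free}. Let $\Omega$ be the operator on $\pi^R$ acting on $\pi(m)$ by $m(m+d-2)$. It preserves each $\cD_j$ and the subring $\cD^{\mathrm{ev}}$, and it acts on $\cD_j/\cD_{j-1}$ by
\[
\omega_j=(m_\pi+j)(m_\pi+j+d-2).
\]
Throughout we write
\[
y=\la_1,\qquad \Pi(u)=\prod_{j=2}^n(u^2-\la_j^2).
\]

\subsection{Preliminaries}
Let $\mathsf F=S^2(V_H\otimes_\R\C)$, and let $\mathsf m:\mathsf F\to U(\fg_\C)$ be the $H$-equivariant map with $\mathsf m(u^2)=Y(u)^2$. Put
\[
\mathsf u_j^+=\sum_\zeta(\zeta e_j)^2,\qquad\mathsf u_j^-=\sum_\zeta(\zeta f_j)^2,\qquad\mathsf u=\sum_j(\mathsf u_j^++\mathsf u_j^-).
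\]
Then $\mathsf u$ is the sum of the squares of an orthonormal basis for $\Re(\cdot,\cdot)$, so it is $R$-invariant. Put $\Delta=\mathsf m(\mathsf u)$, and note that $\Delta_1=\mathsf m(\mathsf u_1^+)$.

\begin{lm}\label{L:Delta}
There is $D_\pi\in\cD^{\mathrm{ev}}$ such that $\Omega=D_\pi-\frac12\Delta$ on $\pi^R$.
\end{lm}

\begin{proof}
Write $\Delta=\Delta_++\Delta_-$, using orthonormal bases of $V_H\cap V_1$ and of its orthogonal complement in $V_H$. In type U let $Z\in\fg$ multiply $v_0$ by $i$ and kill $V_H$. It acts on $\pi^R$ as a central element does, hence by a scalar. In the other types put $Z=0$.

The $Y(u)$ occurring in $\Delta_+$, together with $Z$ in type U, lie in $\mathfrak k$. They move $v_0$ along unit speed geodesics of $S$ in an orthonormal frame of directions. So $\Delta_++Z^2$ is the Laplacian of $S$, and it acts on $\pi^R$ by $-\Omega$.

Next, $\fg=\fh\oplus Y(V_H)\oplus\R Z$ is an orthogonal decomposition for the trace form, and $-\frac12\Re\tr(Y(u)Y(u'))=\Re\langle u,u'\rangle$. Hence $\Delta_+-\Delta_-$ is the difference of the Casimir elements of $\fg$ and $\fh$, up to a multiple of $Z^2$. It acts on $\pi^R$ by an element of $\cD^{\mathrm{ev}}$. Now use $\Delta=2\Delta_+-(\Delta_+-\Delta_-)$.
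\end{proof}

\begin{lm}\label{L:tensor}
Let $\beta$ be a functional of regular type $\la$. On $\pi^R$ we have $\beta\circ\Delta=\sum_{i,\pm}\beta_i^\pm$, where $\beta_i^\pm(fv)=f(\la\pm\ell\ee_i)\beta_i^\pm(v)$ for all $f\in\cD$, and
\[
\beta_1^+=\kappa(\la)\,\beta\circ\Delta_1,\qquad\kappa(\la)=\frac{\Pi(y+1)}{\Pi(y)}\Bigl(\frac{2y+1}{2y}\Bigr)^\ve .
\]
\end{lm}

\begin{proof}
Identify $I(\la)\otimes\mathsf F$ with $\Ind_{B_H}^H(\chi_\la\otimes\mathsf F)$ by sending $\xi\otimes\mathsf x$ to $h\mapsto\xi(h)\,h\mathsf x$. Its $R$-fixed vectors are the functions $\Phi_{\mathsf x}$ with constant value $\mathsf x$ on $R$, where $\mathsf x\in\mathsf F^M$ and $M=T_H\cap R$. Thus $\cD$ acts on $\mathsf F^M$, by matrices that are polynomial in $\la$. Filter $\mathsf F$ by the weights of the split torus. The action is then triangular, and on the piece of weight $\mu$ it is the action on $\xi_{\la+\mu}$.

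Let $\eta\in\GL(V_H)$ fix the $e_j$ and change the signs of the $f_j$. It normalizes $H$, $R$ and $N_H$ and centralizes $T_H$, so it acts trivially on $\cD$. Hence the map $\Phi\mapsto\eta\Phi(\eta^{-1}\cdot\eta)$ commutes with $\cD$, and the $\eta$-fixed part of $\mathsf F^M$ is $\cD$-stable. This part has the basis $\mathsf u_j^\pm$, of weights $\pm\ell\ee_j$. As $\la$ is regular, the $2n$ corresponding characters of $\cD$ are distinct. So $\mathsf u=\sum\mathsf w_i^\pm$ is a sum of eigenvectors for these characters.

The line $\C\mathsf u_1^+$ is $B_H$-stable, so $\Phi_{\mathsf u_1^+}$ is the spherical vector of a subrepresentation $I(\la+\ell\ee_1)$. Therefore $\mathsf w_1^+=\kappa(\la)\mathsf u_1^+$ for a rational function $\kappa$ that is defined at all regular points.

Consider the pairing
\[
[v,\xi\otimes\mathsf x]=\int_R\xi(k)\,\beta\bigl(\pi(k)\mathsf m(\mathsf x)v\bigr)\,dk
\]
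between $\pi$ and $I(\la)\otimes\mathsf F$. It is $H$-invariant, and $[v,\Phi_{\mathsf x}]=\beta(\mathsf m(\mathsf x)v)$ for $v\in\pi^R$. So the functionals $\beta_i^\pm=[\,\cdot\,,\Phi_{\mathsf w_i^\pm}]$ have the required properties, and it remains to compute $\kappa$.

We may assume $\Re\la_1>\dots>\Re\la_n>0$. Let $\mathsf u^*$ be the $M$-invariant functional on $\mathsf F$ that kills all weight spaces but the highest and has $\mathsf u^*(\mathsf u_1^+)=1$. It is invariant under the opposite unipotent group $\bar N_H$. The convergent integral
\[
\Phi\longmapsto\Bigl(h\mapsto\int_{\bar N_H}\mathsf u^*(\Phi(\bar nh))\,d\bar n\Bigr)
\]
is an $H$-map to the representation induced from $\chi_{\la+\ell\ee_1}$ on the opposite Borel subgroup. It therefore kills every $\Phi_{\mathsf w_i^\pm}$ except $\Phi_{\mathsf w_1^+}$. At $h=1$, its values on $\Phi_{\mathsf u}=\xi_\la\otimes\mathsf u$ and on $\Phi_{\mathsf u_1^+}$ are $\mathbf c(\la)$ and $\mathbf c(\la+\ell\ee_1)$, where $\mathbf c(\la)=\int_{\bar N_H}\xi_\la$. So $\kappa(\la)=\mathbf c(\la)/\mathbf c(\la+\ell\ee_1)$. By the Gindikin--Karpelevich formula, $\mathbf c(\la)$ is a constant multiple of
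\[
\prod_{i<j}\frac{\Gamma_E(\la_i-\la_j)\,\Gamma_E(\la_i+\la_j)}{\Gamma_E(1+\la_i-\la_j)\,\Gamma_E(1+\la_i+\la_j)}\ \prod_i\Bigl(\frac{\Gamma_\R(2\la_i)}{\Gamma_\R(1+2\la_i)}\Bigr)^\ve ,
\]
and the formula for $\kappa$ follows.
\end{proof}

\subsection{The difference operator}
Let $\beta\ne0$ have regular type $\la$. Lemmas \ref{L:Delta} and \ref{L:tensor} give, for all $f\in\cD$,
\begin{equation}\label{E:diff}
(\Omega f)(\la)=D_\pi(\la)f(\la)+\sum_{i,\pm}A_i^\pm(\la)f(\la\pm\ell\ee_i),\qquad A_i^\pm(\la)=-\frac{\beta_i^\pm(v_\pi)}{2\beta(v_\pi)} .
\end{equation}
The ring $\cD^{\mathrm{ev}}$ separates the points $\la\pm\ell\ee_i$. By Cramer's rule, the $A_i^\pm(\la)$ are the values of rational functions $A_i^\pm$, which depend only on the restriction of $\Omega$ to $\cD^{\mathrm{ev}}$. Since $\beta$ exists for a Zariski dense set of $\la$, the first equation in \eqref{E:diff} is an identity of rational functions. By uniqueness, all the $A_i^\pm$ are obtained from $A_1^+$ by signed permutations of the variables. In particular $A_1^-$ is obtained by replacing $y$ with $-y$.

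\begin{prop}\label{P:shape}
There are complex numbers $\nu_1,\dots,\nu_{2n+\ve}$ with $\sum\nu_j=\ell m_\pi$ such that
\[
A_1^+(\la)=\frac{Q_\pi(y)}{\ell^2\,y^\ve\,\Pi(y)},\qquad Q_\pi(y)=\prod_{j=1}^{2n+\ve}\bigl(y+\tfrac12+\nu_j\bigr).
\]
\end{prop}

\begin{proof}
Put $B^\pm=\Pi(y)A_1^\pm$ and $C_u=\prod_{j=1}^n(u^2-\la_j^2)\in\cD_2$.

\emph{Step 1: $B^+$ depends only on $y$.} Since $\Omega$ preserves levels and parity, $(\Omega-\omega_2)C_u$ is a constant $g_1(u)$, and $(\Omega-\omega_4)(C_uC_{u'})$ is an element $g_2(u,u';\la)$ of $\cD_2$. Both depend polynomially on $u$ and $u'$. If we substitute $u=y$, all terms of \eqref{E:diff} vanish except the two shifts of $\la_1$. The first identity becomes
\begin{equation}\label{E:one}
-\ell(2y+\ell)B^++\ell(2y-\ell)B^-=g_1(y).
\end{equation}
In the second identity we also substitute $u'=y-\ell$, which removes the shift by $-\ell\ee_1$. We obtain
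\begin{equation}\label{E:two}
4\ell^2y(2y+\ell)\,\Pi(y-\ell)\,B^+=g_2(y,y-\ell;\la).
\end{equation}
So the poles of $B^+$ lie on $y(2y+\ell)\Pi(y-\ell)=0$, and by symmetry those of $B^-$ lie on $y(2y-\ell)\Pi(y+\ell)=0$. By \eqref{E:one}, $B^+$ has no pole along $\Pi(y-\ell)=0$. Thus $\Pi(y-\ell)$ divides the right side of \eqref{E:two}. That side has degree at most $2$ in each of $\la_2,\dots,\la_n$, so the quotient depends only on $y$. Hence $y(2y+\ell)B^+$ is a polynomial in $y$.

\emph{Step 2: $y^\ve B^+$ is a polynomial.} Taking $f=1$ in \eqref{E:diff} shows that $\sum A_i^\pm=\omega_0-D_\pi$ is a polynomial. By Step 1, only $A_1^+$ can have a pole along $2y+\ell=0$, so it has none. In types R and C, take also $f=\la_1\cdots\la_n$. If $A_1^+$ has residue $\rho$ along $y=0$, then $A_1^-$ has residue $-\rho$, and the polynomial $\Omega f$ has residue $2\ell\rho\,\la_2\cdots\la_n$. So $\rho=0$.

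\emph{Step 3: the leading coefficients.} The case $f=1$ lets us rewrite \eqref{E:diff} as
\[
(\Omega-\omega_0)f=\sum_{i,\pm}A_i^\pm\cdot\bigl(f(\la\pm\ell\ee_i)-f(\la)\bigr).
\]
Take $f=C_u^{j/2}$ with $j=2$ or $4$. Divide by $jf$ and let $y\to\infty$, the other variables being fixed and generic. The left side tends to $(\omega_j-\omega_0)/j=j+2m_\pi+d-2$. The terms with $i>1$ tend to $0$, since $A_i^\pm=O(y^{-2})$. Write $A_1^\pm=A_{\rm e}\pm A_{\rm o}$ with $A_{\rm e}$ even and $A_{\rm o}$ odd in $y$. Then
\[
(j-1+o(1))\,\ell^2y^{-2}A_{\rm e}+(1+o(1))\,2\ell y^{-1}A_{\rm o}\longrightarrow j+2m_\pi+d-2 .
\]
Solving these two linear relations gives $\ell^2y^{-2}A_{\rm e}\to1$ and $2\ell y^{-1}A_{\rm o}\to2m_\pi+d-1$. Since $\ell(d-1)=2n+\ve$, this says that
\[
\ell^2A_1^+=y^2+\bigl(\ell m_\pi+\tfrac12(2n+\ve)\bigr)y+O(1).
\]
Thus $Q_\pi=\ell^2y^\ve B^+$ is monic of degree $2n+\ve$, and its roots have the stated sum.
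\end{proof}

Combining the proposition with \eqref{E:diff} and Lemma \ref{L:tensor}, we obtain the following.

\begin{cor}\label{C:beta}
Every functional $\beta$ of regular type $\la$ on $\pi$ satisfies
\[
\beta(\Delta_1v_\pi)=-\frac{2^{1+\ve}}{\ell^2}\cdot\frac{Q_\pi(y)}{(2y+1)^\ve\,\Pi(y+1)}\,\beta(v_\pi).
\]
\end{cor}

\section{Proof of Theorems \ref{T:2} and \ref{T:3}}\label{S:pf23}

\subsection{Solving the difference equation}
For generic $\pi$, and with the $\nu_j$ of Proposition \ref{P:shape}, put
\[
\Lambda_\pi(s)=\prod_j\Gamma_E(s+\nu_j).
\]
For any meromorphic function $\Lambda$ put
\[
\mathbf L(\la;\Lambda)=\frac{\prod_i\Lambda(\la_i+\frac12)}{\prod_{i<j}\Gamma_E(1+\la_i+\la_j)\prod_i\Gamma_\R(1+2\la_i)^\ve}.
\]
When $\Lambda=L(\cdot,\phi_\pi)$, this is the quotient of $L$-factors in Theorem \ref{T:3}.

\begin{prop}\label{P:solve}
For irreducible generic $\pi$, we have $\Psi(v_\pi,\la)=C\,\mathbf L(\la;\Lambda_\pi)$ with a constant $C\ne0$.
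\end{prop}

\begin{proof}
Put $g(y)=\beta_\la(v_\pi)$. By Lemma \ref{L:shift} and Corollary \ref{C:beta},
\[
g(y+\ell)=\frac{Q_\pi(y)}{4\pi^2(2y+1)^\ve\,\Pi(y+1)}\,g(y)
\]
for regular $\la\in\mathcal C$, and so for all $\la\in\mathcal C$. Fix $\la_2,\dots,\la_n$. The same equation is satisfied by
\[
g_0(y)=\frac{\Lambda_\pi(y+\frac12)}{\Gamma_\R(1+2y)^\ve\prod_{j>1}\Gamma_E(1+y+\la_j)\Gamma_E(1+y-\la_j)} .
\]
So $g/g_0$ is holomorphic and $\ell$-periodic for large $\Re y$. On a vertical strip, $g$ is bounded by Lemma \ref{L:conv}. The numerator of $g_0$ has two more gamma factors than its denominator, and each factor decays like a power of $|\Im y|$ times $e^{-\pi|\Im y|/2\ell}$. Hence
\[
|g/g_0|\ll(1+|\Im y|)^k\,e^{\pi|\Im y|/\ell}
\]
for some $k$. A non-constant Fourier mode of period $\ell$ grows at least like $e^{2\pi|\Im y|/\ell}$ in one direction. So $g/g_0$ is constant. By \eqref{E:unfold}, the quotient $\Psi(v_\pi,\la)/\mathbf L(\la;\Lambda_\pi)$ is independent of $\la_1$ on $\mathcal C$.

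Consider the set of all $\mu+s(1,\dots,1)$, where $\mu$ lies in a given ball about $0$ and $\Re s$ is large. It is open, convex and symmetric, and it meets $\mathcal C$. By \eqref{E:gauge} and the properties of $W_\la$, the quotient is holomorphic and symmetric on this set. Being independent of $\la_1$, it is constant. It is non-zero by Lemma \ref{L:nonzero} and Proposition \ref{P:free}.
\end{proof}

\subsection{Identification with the $L$-factor}
We now prove that $\Lambda_\pi=L(\cdot,\phi_\pi)$. We use three known facts. Note that all non-degenerate characters of $N_G$ are conjugate under $T_G$.
\begin{itemize}
\item[(F1)] An irreducible $\pi$ is generic if and only if its associated variety contains a regular nilpotent element. In that case $\pi$ is isomorphic to its standard module, which is induced from an unramified twist of a generic tempered representation (\cite{Kos}, \cite[Theorem 6.2]{Vog}).
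\item[(F2)] Let $\sigma$ be an irreducible generic representation of a Levi subgroup. Realize the representations $\pi_t$ induced from its unramified twists $\sigma_t$, $t\in\C^k$, on a common space. The Whittaker functionals of $\pi_t$ form a line, spanned by a functional that is holomorphic in $t$ \cite[\S\S15.4, 15.6]{Wal}. The estimate \eqref{E:gauge} then holds locally uniformly in $t$.
\item[(F3)] If an irreducible generic $\pi$ is a subquotient of $\Ind_{B_G}^G\chi$, and $\phi_\chi$ is the parameter defined by $\chi$, then $\phi_\pi$ and $\phi_\chi$ have the same $\gamma$-factor (\cite[Theorem 3.5]{Sha}, \cite[Theorem 4]{LR}). Thus $L(1-s,\phi_\pi)/L(s,\phi_\pi)$ and $L(1-s,\phi_\chi)/L(s,\phi_\chi)$ have the same divisor.
\end{itemize}

Write a character $\chi$ of $T_G$ as $\prod_{j=1}^n(z_j/|z_j|)^{k_j}|z_j|_E^{t_j}$, where $z_j$ is the eigenvalue on $e_j$, and $k_j\in\{0,1\}$ in type R. In type U there is a further factor $z_0^{k_0}$, where $z_0$ is the eigenvalue on $v_0$. Then
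\[
L(s,\phi_\chi)=\Gamma_\C(s+|k_0|)^\ve\prod_{j=1}^n\prod_\pm\Gamma_E\bigl(s\pm t_j+\tfrac\ell2|k_j|\bigr).
\]

\begin{lm}\label{L:ps}
Let $t$ be regular. Then $\pi=\Ind_{B_G}^G\chi$ satisfies $\Lambda_\pi=L(\cdot,\phi_\chi)$.
\end{lm}

\begin{proof}
The representation $\pi$ is irreducible \cite{SV} and generic. The derivatives of evaluation at $1$ form a Verma module $\mathcal V$ of functionals on $\pi$. Each character by which $T_H$ acts on a functional in $\mathcal V$ is $\chi\delta_G^{1/2}$ times a Laurent monomial in the $z_j$ and $\bar z_j$, in which the exponents of $z_1$ and $\bar z_1$ are non-negative. (In type R there are no $\bar z_j$.)

The Lie algebra opposite to that of $N_G$ is the sum of its intersection with $\fh$ and the spaces $Y(Ef_j)$. So, as an $\fh$-module, $\mathcal V$ has a filtration by Verma modules whose highest weights are
\[
\chi\delta_G^{1/2}\prod_jz_j^{a_j}\bar z_j^{b_j}\qquad(a_j,b_j\ge0),
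\]
each occurring once. Since $t$ is regular, these modules have distinct infinitesimal characters. Thus the filtration splits, and each of these weights is carried by a non-zero $N_H$-invariant functional.

Choose the monomial of least degree for which the weight is trivial on $M$. The resulting functional $\beta$ has the regular type
\[
\la_j=-\tfrac12-t_j-\tfrac\ell2|k_j| .
\]
The weight of $\beta\circ\Delta_1\in\mathcal V$ is that of $\beta$ times $|z_1|^{-2}$. By minimality it involves a negative exponent of $z_1$ or $\bar z_1$, so $\beta\circ\Delta_1=0$. Since $\beta(v_\pi)\ne0$, Corollary \ref{C:beta} gives $Q_\pi(\la_1)=0$. That is, $t_1+\frac\ell2|k_1|$ is one of the $\nu_j$.

The class of $\pi$ does not change when $\chi$ is replaced by a Weyl conjugate. So all the $2n$ distinct numbers $\pm t_j+\frac\ell2|k_j|$ are among the $\nu_j$. This proves the lemma in types R and C.

In type U one number remains. The group $T_G\cap K=\U(1)^{n+1}$ acts on $V_1=\C^{n+1}$ coordinatewise, so the character $\chi$ first occurs in $\cH_m$ for $m=\sum_{j=0}^n|k_j|$. By Frobenius reciprocity this is $m_\pi$. The relation $\sum\nu_j=m_\pi$ shows that the remaining number is $|k_0|$.
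\end{proof}

\begin{lm}\label{L:deform}
Let $\pi_t$ be a family as in $(\mathrm F2)$, with parameters $\phi_t$. Suppose that $\pi_t$ is irreducible and $\Lambda_{\pi_t}=L(\cdot,\phi_t)$ for all $t$ in a dense subset of $\C^k$ or of $i\R^k$. Let $m_0$ be the least level occurring in $\pi_t$, which does not depend on $t$. Then for every $t$ and every $v\in\pi_t(m_0+j)$,
\[
\Psi(v,\la)=f(\la)\,\mathbf L(\la;L(\cdot,\phi_t))
\]
for some $f\in\cD_j$ that has the parity of $j$ in $\la_1$.
\end{lm}

\begin{proof}
For $t$ in the dense subset, this follows from Propositions \ref{P:free} and \ref{P:solve} and from \eqref{E:eigen}. Let $t$ vary in a ball about $0$, and $\la$ in a small open set far inside the region of convergence. By (F2), the quotient $\Psi(v,\la)/\mathbf L(\la;L(\cdot,\phi_t))$ is holomorphic in $t$. The polynomials $f$ in question form a fixed finite-dimensional space. Membership in this space is expressed by linear relations among finitely many values in $\la$. These relations hold for all $t$ by analytic continuation.
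\end{proof}

\begin{prop}\label{P:L}
Every irreducible generic $\pi$ satisfies $\Lambda_\pi=L(\cdot,\phi_\pi)$.
\end{prop}

\begin{proof}
By Casselman's theorem, $\pi$ is a quotient of some $\Ind_{B_G}^G\chi$. Its Whittaker functional pulls back to this representation, and $v_\pi$ lifts to a vector of the same level. By Lemmas \ref{L:ps} and \ref{L:deform} and Proposition \ref{P:solve}, the function
\[
\Lambda_\pi(y+\tfrac12)/L(y+\tfrac12,\phi_\chi)
\]
is an even or odd polynomial in $y$. With (F3), it follows that
\begin{equation}\label{E:gamma}
\frac{\Lambda_\pi(1-s)}{\Lambda_\pi(s)}\quad\text{and}\quad\frac{L(1-s,\phi_\pi)}{L(s,\phi_\pi)}\quad\text{have the same divisor.}
\end{equation}

Suppose that $\pi$ is tempered. By Lemma \ref{L:conv}, $\beta_\la(v_\pi)$ is holomorphic for $\Re\la_1>\dots>\Re\la_n>-\frac12$. In this region the gamma factors in \eqref{E:unfold} and in the denominator of $\mathbf L$ are finite and non-zero. Proposition \ref{P:solve} then shows that $\Lambda_\pi(s)$ has no pole for $\Re s>0$. The same is true of $L(s,\phi_\pi)$, and neither function has zeros. So \eqref{E:gamma} implies that they have the same poles, counted with multiplicity. A product $\prod\Gamma_E(s+\nu_j)$ is determined by its poles, and so $\Lambda_\pi=L(\cdot,\phi_\pi)$.

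In general, (F1) gives $\pi\cong\pi_{t_0}$ for a family $\pi_t$ as in (F2) with $\sigma$ tempered, and then $\phi_\pi=\phi_{t_0}$. For $t$ in a dense subset of $i\R^k$, the representation $\pi_t$ is irreducible \cite{SV}, generic and tempered. So Lemma \ref{L:deform} applies with $j=0$. It shows that $\Psi(v_\pi,\la)$ is a constant multiple of $\mathbf L(\la;L(\cdot,\phi_\pi))$. Comparison with Proposition \ref{P:solve} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:3}}
The formula for $v_\pi$ follows from Propositions \ref{P:solve} and \ref{P:L} after rescaling. The rescaled newform is unique because newforms span a line. The formula for oldforms follows from \eqref{E:eigen} and \eqref{E:unfold} by analytic continuation. \qed

\subsection{Proof of Theorem \ref{T:2}}
(1) By Propositions \ref{P:shape} and \ref{P:L}, we have $\ell m_\pi=\sum\nu_j=\ell a_\pi$. The remaining assertions are Proposition \ref{P:free} and the count of $\dim\cD_j$.

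\smallskip
(2) In types R and C we replace $\pi$ by $\pi^+$ or $\pi^-$ as in \S\ref{SS:old}, so that \S\S\ref{S:harm} and \ref{S:pf1} apply with $r=n$. Suppose that $\pi$ is not generic and has a newform $v_\pi$, of level $m_0$. Filter the $K$-finite vectors of $\pi$ by the images of $v_\pi$ under the elements of $\sH$ of order at most $i$. This is a good filtration, so the support in $\fp_\C$ of its graded module is the associated variety.

By (F1), every $X$ in this variety is a nilpotent matrix of size $2n+1$ that is not regular. Such an $X$ has rank less than $2n$, so $\adj X=0$ and $\theta_n(X,v_0)=0$. Hence some power $\theta_n(\cdot,v_0)^k$ annihilates the graded module. This means that $D_n^kv_\pi=Tv_\pi$ for some $T\in\sH$ of order less than $2nk$.

By \eqref{E:span}, there is a linear combination $D'$ of products of $k$ of the $D_j$, not involving $D_n^k$, such that $\pr_{m_0+2k}(D_n^k-D')v_\pi=0$. Therefore
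\[
(D_n^k-D')v_\pi\in\pi_{m_0+2k-2}=\cD^{\mathrm{ev}}_{2k-2}\,v_\pi ,
\]
where $\cD^{\mathrm{ev}}_{2k-2}$ is spanned by the products of fewer than $k$ of the $D_j$. Since the $D_j$ are algebraically independent, $v_\pi$ is killed by a non-zero element of $\cD^{\mathrm{ev}}$. By Theorem \ref{T:1}(2), the module $\pi^R$ is torsion. If $\pi$ is tempered, this contradicts Theorem \ref{T:1}(3), so there is no newform and $\pi^R=0$. \qed

\end{document}
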